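\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{rmrk}[theorem]{Remark}
\newenvironment{remark}{\begin{rmrk}\em}{\end{rmrk}}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\avg}{\overline{m}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\proof}{\noindent\textsc{Proof.} }
\newcommand{\proofof}[1]{\noindent\textsc{Proof of #1.} }
\newcommand{\qed}{\hfill{\small Q.E.D.}\par\medskip}

\begin{document}

\title{\textbf{Ergodicity and infinite mixing for the H\'enon--Devaney map
and other two-dimensional Boole maps}}
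\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the area-preserving maps $(q,p)\mapsto(q+p+h(q),\,p+h(q))$ of
the plane whose force $h$ is an inner function of the upper half-plane.
The case $h(q)=-1/q$ is the H\'enon--Devaney map, which comes from the
restricted three-body problem and whose ergodicity is a question dating
from 1981. We prove that this map is conservative and ergodic, that it is
Hopf--Krickeberg mixing with rate $2\pi^2 n\log n$, and that it is
global-local mixing. Its occupation times, divided by $\log\log n$, have an
exponential limit law. The same holds, up to constants, for all rational
inner forces that vanish at infinity. For an arbitrary inner force we give
an exact formula for the correlations, and show that the map is either
totally dissipative or conservative and ergodic. For odd forces, an
integral test decides which.
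\end{abstract}

\section{Introduction}
\label{sec-intro}

The Boole map $q\mapsto q-1/q$ preserves the Lebesgue measure of the line
and has an indifferent fixed point at infinity. It is the most classical
example in infinite ergodic theory. Adler and Weiss \cite{aw} proved that
it is ergodic, and the work of Letac \cite{let} and Aaronson \cite{a78,a97}
explained why it is so tractable. It extends to a holomorphic self-map of
the upper half-plane, so it sends Cauchy laws to Cauchy laws, and its
statistics can be read from a single complex orbit.

If the term $-1/q$ is used as a force instead of a velocity, one obtains
the recursion $q_{n+1}-2q_n+q_{n-1}=-1/q_n$. In the variables $y=q_n$,
$x=q_{n-1}-q_n$ it is the area-preserving map
\begin{equation}\label{hd}
  (x,y)\longmapsto\Big(x+\frac1y,\ y-\frac1y-x\Big),
\end{equation}
which H\'enon derived as an asymptotic form of the restricted three-body
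problem; see \cite{dev,hen}. Devaney \cite{dev} proved in 1981 that it is
topologically conjugate to the baker transformation, and its topological
dynamics has been studied further in \cite{lena,lm}. The question of its
ergodicity goes back to Devaney's paper. As far as we know it has remained
open, as has the question whether almost every orbit is recurrent.
Informally, (\ref{hd}) describes a particle in the potential $\log|q|$. A
flight of energy $E$ lasts a time of order $e^E$, and each passage through
the singularity changes $E$ by a heavy-tailed amount.

Beyond ergodicity, one wants to know in what sense a map $T$ preserving an
infinite measure $m$ is mixing. Two notions are in common use.
\emph{Hopf--Krickeberg mixing} \cite{hopf,kr} asks for a sequence
$(\beta_n)$ such that
\begin{equation}\label{hk}
  \lim_{n\to\infty}\beta_n\,m((f\circ T^n)\,g)=m(f)\,m(g)
\end{equation}
for sufficiently regular integrable $f,g$, where $m(f):=\int f\,dm$.
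\emph{Global-local mixing}, introduced by Lenci \cite{l}, asks that
\begin{equation}\label{glm}
  \lim_{n\to\infty}m((F\circ T^n)\,g)=\avg(F)\,m(g)
\end{equation}
for all $g\in L^1$ and all $F$ in a class of bounded functions having an
infinite-volume average $\avg(F)$.

Bonanno, Giulietti and Lenci \cite{bgl,boole} proved (\ref{glm}) for two
classes of one-dimensional maps with an indifferent fixed point and for the
Boole map. Their results were extended in \cite{bl,cl,cm}. Property
(\ref{hk}) is known for many maps with regularly varying return times of
positive index, including invertible ones \cite{mt,mel}; see \cite{a26} for
recent work on inner functions of one variable. In the Hamiltonian setting,
the known examples are mainly periodic systems, such as the Lorentz gas
\cite{pene}, and systems approximated by periodic ones \cite{dn}. The map
(\ref{hd}) has no translation symmetry, and its return sequence turns out
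to be as slow as $\log\log n$, so it lies outside these theories.

In this paper we prove that (\ref{hd}) is conservative and ergodic, and
that it satisfies both (\ref{hk}) and (\ref{glm}). We do so by developing a
Hamiltonian counterpart of Aaronson's theory, in which $-1/q$ is replaced
by an arbitrary inner function.

No hyperbolic theory is used. In suitable coordinates, $T$ is a holomorphic
self-map of one product of half-planes, and $T^{-1}$ of another. The
corresponding Hardy spaces and their conjugates fill $L^2(\R^2)$, and the
transfer from one space to the other is given by an algebraic identity.
This expresses the correlations exactly in terms of two complex orbits.
Two related ideas come from elsewhere. Hardy spaces indexed by quadrants
were used by Slipantschuk, Bandtlow and Just \cite{sbj} for Anosov maps of
the torus built from Blaschke products (see also \cite{ps}), and the
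splitting into outgoing and incoming subspaces is that of Lax and Phillips
\cite{lp}.

Section \ref{sec-setup} defines the maps and states the results, and
Section \ref{sec-appl} draws some limit theorems from them. Section
\ref{sec-first} introduces the complex orbits and proves the dichotomy
between dissipativity and ergodicity. The exact formula and (\ref{hk}) are
proved in Section \ref{sec-hk}, recurrence in Section \ref{sec-rec}, and
(\ref{glm}) in Section \ref{sec-glm}. Three elementary computations are
left to Appendix \ref{sec-tech}.

\section{Setup and results}
\label{sec-setup}

\subsection{Maps of the plane}

Let $\HH$ be the open upper half-plane and $m$ the Lebesgue measure on
$\R^2$. We study the maps
\begin{equation}\label{map}
  T(q,p):=(q+p+h(q),\ p+h(q)),
\end{equation}
under the following standing assumption.
\begin{itemize}
\item[(A1)] $h$ is \emph{inner}: it is a holomorphic map $\HH\to\HH$ whose
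  boundary values, also denoted by $h$, are real almost everywhere.
\end{itemize}
Being a composition of two shears, $T$ is invertible mod $m$ and preserves
$m$. We write $(q_n,p_n):=T^n(q,p)$ and $S_nf:=\sum_{k=0}^{n-1}f\circ T^k$.
Two subclasses of (A1) will be considered.
\begin{itemize}
\item[(A2)] $\displaystyle h(q)=\int\frac{d\sigma(t)}{t-q}$, where $\sigma$
  is a compactly supported singular positive measure of mass
  $c\in(0,\infty)$.
\item[(A3)] $h$ is odd. Equivalently, $h(iu)$ is purely imaginary for $u>0$.
\end{itemize}
The H\'enon--Devaney map (\ref{hd}) is the case $\sigma=\delta_0$, $c=1$,
with $(x,y)=(-p,q)$. Under (A2) we set
\[
  \ell_n:=\sqrt{2c\log n}.
\]

\subsection{Recurrence and ergodicity}

Recall the Hopf decomposition \cite[\S1.1]{a97}. The \emph{conservative
part} $\cC$ of $T$ is, mod $m$, the set where $S_nf\to\infty$, for any
strictly positive $f\in L^1$. The map is \emph{conservative} if $\cC$ has
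full measure, and \emph{totally dissipative} if $\cC$ is null.

\begin{theorem}\label{thm-dich}
Under {\rm (A1)}, $T$ is either totally dissipative, or conservative and
ergodic. In the second case it has no non-constant bounded eigenfunctions.
\end{theorem}

A sequence of functions on $\R^2$ converges \emph{in the strong
distributional sense} if it converges in law, to the same limit, under
every probability measure $\nu\ll m$ \cite[\S3.6]{a97}.

\begin{theorem}\label{thm-main}
Under {\rm (A2)}, $T$ is conservative and ergodic. Moreover, for every
$f\in L^1$,
\[
  \frac{2\pi^2c}{\log\log n}\,S_nf\ \longrightarrow\ m(f)\,\mathcal E
\]
in the strong distributional sense, where $\mathcal E$ is an exponential
random variable of mean $1$.
\end{theorem}

This settles the question for all rational inner forces.

\begin{corollary}\label{cor-rat}
Let $h(q)=\alpha q+\beta-\sum_{j=1}^Nc_j/(q-t_j)$, with $N\ge1$,
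$\alpha\ge0$, $c_j>0$ and $\beta,t_j\in\R$. If $\alpha=\beta=0$, then $T$
is conservative and ergodic. Otherwise it is totally dissipative.
\end{corollary}

For odd forces there is a complete criterion.

\begin{theorem}\label{thm-odd}
Assume {\rm (A3)} and set $W(u):=1+\int_1^u\im h(it)\,dt$. Then $T$ is
conservative and ergodic if
\begin{equation}\label{test}
  \int_1^\infty\frac{du}{u\,W(u)}=\infty,
\end{equation}
and totally dissipative otherwise.
\end{theorem}

\begin{remark}
For the H\'enon--Devaney map $W(u)=1+\log u$, so (\ref{test}) only just
holds. For $h(q)=-\sum_{j\ge1}2q/(q^2-t_j^2)$ with $t_j=\exp\exp(j^\gamma)$
and $\gamma>0$, one has $W(u)\asymp\log u\,(\log\log u)^{1/\gamma}$. This
map is therefore conservative exactly when $\gamma\ge1$. We do not have a
necessary and sufficient test for general forces satisfying only (A1).
\end{remark}

\subsection{Infinite mixing}

\begin{theorem}\label{thm-hk}
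Assume {\rm (A2)}. Let $f,g$ be continuous almost everywhere and bounded in
modulus by a multiple of $(1+q^2)^{-1}(1+p^2)^{-1}$. Then
\[
  \lim_{n\to\infty}2\pi^2c\,n\log n\ m((f\circ T^n)\,g)=m(f)\,m(g).
\]
\end{theorem}

In particular, for the H\'enon--Devaney map and bounded sets $A,B$ of
positive area with null boundaries,
\[
  m(A\cap T^{-n}B)\sim\frac{m(A)\,m(B)}{2\pi^2\,n\log n}.
\]
The theorem is deduced from an exact formula, Theorem \ref{thm-exact},
which holds for every inner force.

To define infinite-volume averages we need a family of large boxes. We take
the centered rectangles and their images under the free motion:
\[
  V_{A,B,\theta}:=\{(q,p):\ |p|\le B,\ |q-\theta p|\le A\},
  \qquad A,B>0,\quad\theta\in\R .
\]
Call a bounded Borel function $F$ \emph{admissible} if it is uniformly
continuous in $p$, with a modulus of continuity independent of $q$. An
admissible $F$ is a \emph{global observable} if the limit
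\[
  \avg(F):=\lim_{A,B\to\infty}\frac1{4AB}\int_{V_{A,B,\theta}}F\,dm
\]
exists uniformly in $\theta$ and does not depend on $\theta$. For example,
every almost periodic function is a global observable.

\begin{theorem}\label{thm-glm}
Assume {\rm (A2)} and let $g\in L^1$.
\begin{itemize}
\item[(a)] For every admissible $F$, as $n\to\infty$,
  \[
    m((F\circ T^n)\,g)-\frac{m(g)}\pi\int_\R F(np,p)\,
    \frac{\ell_n\,dp}{p^2+\ell_n^2}\ \longrightarrow\ 0 .
  \]
  The convergence is uniform over all $F$ with a given bound and a given
  modulus of continuity in $p$.
\item[(b)] The limit {\rm (\ref{glm})} holds for every global observable
  $F$. In the terminology of \cite{bgl}, $T$ is {\bf (GLM2)}.
\end{itemize}
\end{theorem}

\section{Applications}
\label{sec-appl}

Throughout this section we assume (A2).

\subsection{Position and momentum on large and small scales}

\begin{proposition}
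In the strong distributional sense:
\begin{itemize}
\item[(a)] $(q_n/(n\ell_n),\ p_n/\ell_n)$ converges to $(X,X)$, where $X$ is
  a standard Cauchy variable;
\item[(b)] $(q_n,p_n)$ mod $\Z^2$ converges to the uniform law on the torus.
\end{itemize}
\end{proposition}

\proof For (a), let $\psi$ be bounded and Lipschitz, and apply Theorem
\ref{thm-glm}(a) to $F_n(q,p):=\psi(q/(n\ell_n),p/\ell_n)$. The line
integral there, with its factor $1/\pi$, is the expectation of $\psi(X,X)$.
For (b), apply Theorem \ref{thm-glm}(b) to the non-trivial characters of the
torus, which are global observables with average zero. \qed

\subsection{Square boxes are not enough}

The next statement explains our choice of boxes.

\begin{proposition}
There is an admissible $F$, with $0\le F\le1$, whose average over every
square of side $L$ parallel to the axes is at most $1/L$, and such that
$\limsup_nm((F\circ T^n)g)=1$ for every probability density $g$.
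\end{proposition}

\proof Take integers $n_1\ge2$ and $n_{k+1}>n_k^2$. Set
$F(q,p):=\max\{0,1-|p-q/n_k|\}$ if $n_k\le|q|\le n_k^2$, and $F:=0$
elsewhere. The integral of $F$ on any vertical line is at most 1. Since
$F(n_kp,p)=1$ for $1\le|p|\le n_k$, Theorem \ref{thm-glm}(a) gives
$m((F\circ T^{n_k})g)\to1$. \qed

\section{First proofs}
\label{sec-first}

From now on $C$ denotes a positive constant that may depend on $h$ and on
finitely many fixed points, but never on time. We write $A_n\asymp B_n$ if
$C^{-1}\le A_n/B_n\le C$.

\subsection{Complex orbits}

Let $D_+:=\HH\times\HH$ and $D_-:=\HH\times(-\HH)$. Formula (\ref{map})
defines a holomorphic self-map of $D_+$, and
\[
  T^{-1}(q,p)=(q-p,\ p-h(q-p))
\]
defines a holomorphic self-map of $D_-$. We keep the notation $(q_n,p_n)$
for the orbit of a point $z\in D_+$. To $w=(\xi,\eta)\in D_+$ we attach the
point $w^*:=(\xi,\bar\eta)\in D_-$ and its backward orbit
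$T^{-n}w^*=:(s_n,-d_n)$. Thus $s_n,d_n\in\HH$ and
\begin{equation}\label{back}
  s_0=\xi,\quad d_0=-\bar\eta,\quad s_{n+1}=s_n+d_n,\quad
  d_{n+1}=d_n+h(s_{n+1}).
\end{equation}
Observe that $(s_{n+1},d_n)_{n\ge0}$ is itself a forward orbit in $D_+$.

Let $u_n,v_n$ be the imaginary parts of the coordinates of $T^n(i,i)$. Both
sequences increase, and $u_n\ge n+1$. Harnack's inequality, applied to the
positive harmonic functions $\im q_n$ and $\im p_n$ on $D_+$, shows that for
fixed $z$ and $w$
\begin{equation}\label{comp}
  \im q_n\asymp\im s_n\asymp u_n\asymp u_{n+1},\qquad
  \im p_n\asymp\im d_n\asymp v_n\asymp v_{n+1}.
\end{equation}
The basic quantity is
\[
  a_n:=\frac1{\pi^2}\sum_{k=0}^{n-1}\frac1{u_kv_k}.
\]
Its terms decrease, so $a_{kn}\le k\,a_n$. The next two lemmas are proved in
Appendix \ref{sec-tech}.

\begin{lemma}\label{lem-orbit}
Under {\rm (A2)}, for all $z,w\in D_+$, we have $p_n\sim d_n\sim i\ell_n$
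and $q_n\sim s_n\sim in\ell_n$. In particular
$a_n\sim\log\log n/(2\pi^2c)$.
\end{lemma}

\begin{lemma}\label{lem-test}
Under {\rm (A3)}, $v_n\to\infty$. Moreover $a_n\to\infty$ if and only if
{\rm (\ref{test})} holds.
\end{lemma}

\subsection{Hardy spaces}

For $\xi\in\HH$ let $P_\xi(t):=\pi^{-1}\im\xi/|t-\xi|^2$ be the Cauchy
density. For $w=(\xi,\eta)\in D_+$ set $P_w(q,p):=P_\xi(q)P_\eta(p)$, and
let $P:=P_{(i,i)}$. We denote by $\cP$ the real linear span of the $P_w$. It
is dense in the real space $L^1$, and each $g\in\cP$ satisfies $|g|\le CP$.

For $r\in\{2,\infty\}$, let $H^r_+$ be the space of $X\in L^r(\R^2)$ whose
Poisson integral $w\mapsto m(XP_w)$ is holomorphic on $D_+$. Define $H^r_-$
in the same way, using the function $w^*\mapsto m(XP_w)$ on $D_-$. We
identify these functions with their holomorphic extensions, and use the
following standard facts \cite[Ch.~III]{sw}.

A bounded holomorphic function is the Poisson integral of its boundary
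values, and $H^2_\pm\cap H^\infty_\pm$ is dense in $H^2_\pm$. Splitting the
Fourier plane into quadrants gives
\begin{equation}\label{split}
  L^2(\R^2)=H^2_+\oplus\overline{H^2_+}\oplus H^2_-\oplus\overline{H^2_-}.
\end{equation}
The reproducing kernels of $H^2_+$ at $w$ and of $H^2_-$ at $w^*$ are
\[
  K^+_w(q,p)=\frac{-1}{4\pi^2(q-\bar\xi)(p-\bar\eta)},\qquad
  K^-_w(q,p)=\frac1{4\pi^2(q-\bar\xi)(p-\eta)} ,
\]
and on the real plane
\begin{equation}\label{poisson}
  P_w=2\re(K^+_w+K^-_w).
\end{equation}

\begin{lemma}\label{lem-hardy}
If $X\in H^r_+$, then $X\circ T\in H^r_+$, and
$m((X\circ T)P_z)=X(Tz)$ for all $z\in D_+$. The same holds for $H^r_-$,
with $T^{-1}$ and $D_-$ in place of $T$ and $D_+$.
\end{lemma}

\proof For almost every $x\in\R^2$, $T(x+i\eps(1,1))\to Tx$ as
$\eps\to0^+$. If $X$ is bounded and continuous up to the boundary, it
follows that the bounded holomorphic function $X\circ T$ has boundary values
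$X\circ T$, which is the claim. In general, apply this to
$X_\eps:=X(\,\cdot+i\eps(1,1))$. These functions tend to $X$ in $L^2$ if
$r=2$, and weak-$*$ if $r=\infty$. Composition with a measure-preserving
bijection is continuous in both topologies. The proof for $T^{-1}$ is the
same, with $(1,-1)$ in place of $(1,1)$. \qed

\begin{lemma}\label{lem-var}
Let $g\in\cP$ and $|\lambda|=1$. Then
\[
  \Big\|\sum_{k=0}^{n-1}\lambda^k\,g\circ T^k\Big\|_2^2
  \le Cn\sum_{k=0}^{n-1}\eps_k,
\]
where one can take:
\begin{itemize}
\item[(a)] $\eps_k=(u_kv_k)^{-1}$, for every $g$;
\item[(b)] $\eps_k=(u_kv_k)^{-1}(u_k^{-1}+v_k^{-1})$, if $m(g)=0$;
\item[(c)] $\eps_k=u_k^{-2}$, if $g=P_{(\xi,\eta)}-P_{(\xi',\eta)}$.
\end{itemize}
\end{lemma}

\proof Write $g=\sum_jb_jP_{w_j}$ and $g_\pm:=\sum_jb_jK^\pm_{w_j}$. By
(\ref{poisson}), $g$ is the sum of $g_+$, $g_-$ and their conjugates. It is
thus enough to bound the autocorrelations of $g_\pm$ by $C\eps_k$. By Lemma
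\ref{lem-hardy} and the reproducing property, for $k\ge0$,
\[
  \langle g_+\circ T^k,g_+\rangle=\sum_jb_j\,g_+(T^kw_j),\qquad
  \langle g_-\circ T^{-k},g_-\rangle=\sum_jb_j\,g_-(T^{-k}w_j^*).
\]
At a point of $D_\pm$ whose coordinates have imaginary parts $u$ and
$\pm v$, with $u,v$ bounded below, we have $|g_\pm|\le C/(uv)$. If
$\sum_jb_j=0$, the leading terms $1/(qp)$ cancel and we gain a factor
$u^{-1}+v^{-1}$. In case (c), $|g_\pm|\le C/u^2$. Now use (\ref{comp}). \qed

The correlations of $P$ are positive, so
$n\,m(P\,S_nP)\le\|S_{2n}P\|_2^2$. Part (a) therefore gives
\begin{equation}\label{green}
  m(P\,S_nP)\le Ca_n .
\end{equation}

\subsection{The dichotomy}

\proofof{Theorem \ref{thm-dich}} Let $F$ be a bounded function vanishing
outside $\cC$, with $F\circ T=\lambda F$ and $|\lambda|=1$. We show that $F$
is constant on $\R^2$. Taking $F=1_\cC$, and then indicators of invariant
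sets, proves the theorem.

Let $g:=P_{(\xi,\eta)}-P_{(\xi',\eta)}$ and
$G_n:=\sum_{k<n}\lambda^kg\circ T^k$. Then $m(FG_n)=n\,m(Fg)$. By Lemma
\ref{lem-var}(c), $\|G_n\|_2\le C\sqrt n$.

Fix $A\subset\cC$ of finite measure and put $A_n:=\bigcup_{k<n}T^{-k}A$. The
increment $m(A_{n+1})-m(A_n)$ is the measure of the set of points of $A$
that do not return to $A$ within $n$ steps. It tends to zero because
$A\subset\cC$. Hence $m(A_n)=o(n)$. On $\cC\setminus A_n$, the sum $G_n$
involves only values of $g$ on $\cC\setminus A$. Using the Cauchy--Schwarz
inequality on $A_n$, we get
\[
  n\,|m(Fg)|\le\|F\|_\infty\Big(C\sqrt{n\,m(A_n)}
  +n\,\|g1_{\cC\setminus A}\|_1\Big).
\]
Divide by $n$, let $n\to\infty$, and then let $A$ increase to $\cC$. This
gives $m(Fg)=0$.

So the Poisson integral of $F$ does not depend on $\xi$, and $F$ is a
function of $p$ alone. The eigenvalue equation becomes
$F(p+h(q))=\lambda F(p)$ for almost every $(q,p)$. Since $h$ is inner, it
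maps the law $P_i$ to the law $P_{h(i)}$, which is equivalent to the
Lebesgue measure. Thus $F(p+t)=\lambda F(p)$ for almost every $(p,t)$, and
$F$ is constant. \qed

\proofof{Corollary \ref{cor-rat}} If $\alpha=\beta=0$, Theorem
\ref{thm-main} applies. If $\alpha>0$ or $\beta>0$, then $h(q)>0$ for all
$q$ beyond some $R$. The quadrant $\{q>R,\ p>1\}$ is then forward invariant,
and $q_n\to\infty$ on it. So $T$ is not conservative, and Theorem
\ref{thm-dich} shows that it is totally dissipative. The case $\alpha=0$,
$\beta<0$ is symmetric. \qed

\section{Proof of Hopf--Krickeberg mixing}
\label{sec-hk}

The following theorem is the core of the paper. It says that $P_w\circ T^n$
is the real part of a function of $H^\infty_+$, up to a single explicit
term. We write $h[q,s]:=(h(q)-h(s))/(q-s)$.

\begin{theorem}\label{thm-exact}
Assume {\rm (A1)}. Fix $w\in D_+$, define $s_j,d_j$ by {\rm (\ref{back})},
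and set
\begin{align*}
  \Psi_n:={}&-\frac1{(q_n-\bar s_0)(p_n+d_0)}
  -\sum_{k=0}^{n-1}\frac1{(q_k-\bar s_{n-k})(q_{k+1}-\bar s_{n-k-1})}\\
  &-\sum_{k=0}^{n-1}\frac{h[q_k,s_{n-k}]}
  {(p_k+d_{n-k})(p_{k+1}+d_{n-k-1})},
\end{align*}
viewed as a function of $(q_0,p_0)$. Then $\Psi_n\in H^\infty_+$ and, almost
everywhere on $\R^2$,
\begin{equation}\label{pointwise}
  2\pi^2\,P_w\circ T^n=\re\Big[\frac1{(q_0-\bar s_n)(p_0+\bar d_n)}
  +\Psi_n\Big].
\end{equation}
Consequently, for every $z=(q_0,p_0)\in D_+$,
\begin{equation}\label{exact}
  2\pi^2\,m((P_w\circ T^n)\,P_z)=
  \re\Big[\frac1{(q_0-\bar s_n)(\bar p_0+\bar d_n)}+\Psi_n(z)\Big].
\end{equation}
\end{theorem}

\proof Extend $h$ to the lower half-plane by $h(\bar s)=\overline{h(s)}$.
Along a real orbit, set
\[
  Q_k:=q_k-\bar s_{n-k},\qquad \Pi_k:=p_k+\bar d_{n-k}\qquad(0\le k\le n).
\]
By (\ref{map}) and (\ref{back}),
\[
  Q_{k+1}-Q_k=\Pi_{k+1},\qquad
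  \Pi_{k+1}-\Pi_k=h(q_k)-h(\bar s_{n-k}).
\]
Therefore
\begin{equation}\label{tele}
  \frac1{Q_k\Pi_k}-\frac1{Q_{k+1}\Pi_{k+1}}
  =\frac1{Q_kQ_{k+1}}+\frac{h[q_k,\bar s_{n-k}]}{\Pi_k\Pi_{k+1}} .
\end{equation}
On the other hand, (\ref{poisson}) gives
\[
  2\pi^2P_w\circ T^n=\re\Big[\frac1{Q_n\Pi_n}
  -\frac1{(q_n-\bar s_0)(p_n+d_0)}\Big].
\]
Express $1/(Q_n\Pi_n)$ by summing (\ref{tele}) over $k$. Since we take real
parts, the last term of (\ref{tele}) may be replaced by its complex
conjugate. The result is (\ref{pointwise}).

Every term of $\Psi_n$ is holomorphic on $D_+$. The first term and the terms
of the first sum are clearly bounded. A term of the second sum is bounded
where $|q_k-s_{n-k}|\le\frac12\im s_{n-k}$, because the divided difference
is. Elsewhere it is bounded because it equals
\[
  \frac1{q_k-s_{n-k}}\Big(\frac1{p_k+d_{n-k}}-\frac1{p_{k+1}+d_{n-k-1}}\Big).
\]
Each term has the form $X\circ T^k$, where $X$ involves at most one step of
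the dynamics and has the boundary values given by the same formula. By Lemma
\ref{lem-hardy}, $\Psi_n\in H^\infty_+$ and $m(\Psi_nP_z)=\Psi_n(z)$.

The first term in (\ref{pointwise}) extends holomorphically to $D_-$, so its
integral against $P_z$ is its value at $z^*$. This proves (\ref{exact}).
\qed

The asymptotic evaluation of (\ref{exact}) is carried out in Appendix
\ref{sec-tech}. The outcome is as follows.

\begin{lemma}\label{lem-sums}
Under {\rm (A2)}, for all $z,w\in D_+$,
\[
  m((P_w\circ T^n)\,P_z)\sim\frac1{2\pi^2c\,n\log n}.
\]
\end{lemma}

\proofof{Theorem \ref{thm-hk}} Let $\hat\R:=\R\cup\{\infty\}$. Define
finite positive measures $\Lambda_n$ on the compact space
$\hat\R^2\times\hat\R^2$ by
\[
  \Lambda_n(\phi):=2\pi^2c\,n\log n\int\phi(x,T^nx)\,P(x)\,P(T^nx)\,dm(x),
\]
and let $\Lambda:=(Pm)\otimes(Pm)$. By Lemma \ref{lem-sums},
$\Lambda_n(\phi)\to\Lambda(\phi)$ whenever $\phi=(P_z/P)\otimes(P_w/P)$.
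This includes $\phi=1$, so the total masses are bounded.

Under the Cayley transform, the functions $P_\xi/P_i$ become the Poisson
kernels of the disc, whose span is dense in the continuous functions on the
circle. The functions $\phi$ above therefore span a dense subspace of
$C(\hat\R^2\times\hat\R^2)$, and $\Lambda_n\to\Lambda$ weakly. It remains to
apply this to $(g/P)\otimes(f/P)$, which is bounded and continuous
$\Lambda$-almost everywhere. \qed

\section{Proof of recurrence}
\label{sec-rec}

Theorem \ref{thm-hk} shows that the expected number of returns to a bounded
set is infinite. This does not by itself imply recurrence, so we now control
the higher moments of the number of returns.

\subsection{Moments of the occupation times}

Let $\chi_1$ be the probability density on $\R$ proportional to
$\prod_{j=1}^4(t^2+j^2)^{-1}$. By partial fractions,
$\chi_1=\sum_{j=1}^4\omega_jP_{\zeta_j}$, with $\zeta_j:=ji$ and real
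coefficients $\omega_j$. Set $\chi(q,p):=\chi_1(q)\chi_1(p)$, so that
$\chi\in\cP$ and $m(\chi)=1$. Define the positive operator
\[
  L_n\nu:=\frac\chi{a_n}\sum_{j=1}^n\nu\circ T^{-j}.
\]
Then
\begin{equation}\label{iter}
  m(L_n^k\nu)=a_n^{-k}\sum_{j_1,\dots,j_k=1}^n
  m\Big(\nu\prod_{l=1}^k\chi\circ T^{j_1+\dots+j_l}\Big).
\end{equation}

For real integrable functions, write $\nu\simeq g$ if $m(X\nu)=m(Xg)$ for
all $X\in H^\infty_+$. Taking $X=e^{itq}$ and $X=e^{itp}$ with $t\ge0$ shows
that $\nu$ and $g$ then have the same marginals, and in particular the same
integral.

We call $(\nu_n)$ a \emph{$g$-sequence}, for $g\in\cP$, if each $\nu_n$ is a
non-negative function in $L^1\cap L^\infty$ with $\nu_n\simeq g$. Having
fixed marginals, a $g$-sequence is tight.

\begin{lemma}\label{lem-key}
Assume {\rm (A1)} and let $(\nu_n)$ be a $g$-sequence. There are real
functions $e_n$ such that $L_n\nu_n\simeq e_n$ and $|e_n|\le CP$. Under
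{\rm (A2)}, moreover, $e_n\to m(g)\chi$ almost everywhere.
\end{lemma}

\proof Set $\Gamma_n:=a_n^{-1}\sum_{k=0}^{n-1}\nu_n\circ T^{-k}$, so that
$L_n\nu_n=\chi\cdot(\Gamma_n\circ T^{-1})$.

\smallskip
\emph{Step 1: $\Gamma_n$ is a positive pluriharmonic function on $D_-$, up
to a bounded term.} Write $g=\sum_jb_jP_{z_j}$. For
$X\in H^2_+\cap H^\infty_+$, Lemma \ref{lem-hardy} gives
\[
  m(X\Gamma_n)=\frac1{a_n}\sum_{k<n}m((X\circ T^k)\,g)
  =\frac1{a_n}\sum_{k<n}\sum_jb_j\,X(T^kz_j).
\]
So the component of $\Gamma_n$ in $H^2_+$ is
$G_n:=a_n^{-1}\sum_{k<n}\sum_jb_jK^+_{T^kz_j}$. By (\ref{comp}),
$|G_n|\le C_0$ on $\R^2$, with $C_0$ independent of $n$. Put
\[
  r_n:=2\re G_n-2C_0,\qquad U_n:=\Gamma_n-r_n .
\]
Then $-4C_0\le r_n\le0$, hence $U_n\ge0$. By (\ref{split}),
$U_n=2C_0+\re Y_n$ with $Y_n\in H^2_-$. We extend $U_n$ to $D_-$ by this
formula. Under (A2), Lemma \ref{lem-orbit} shows that $r_n$ converges
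pointwise to a constant $\bar r$.

\smallskip
\emph{Step 2: the size of $U_n$.} Fix $w\in D_+$. By (\ref{pointwise}),
$S_nP_w$ is the real part of a function of $H^\infty_+$ plus
\[
  R_n(q,p):=\frac1{2\pi^2}\re\sum_{k<n}\frac1{(q-\bar s_k)(p+\bar d_k)},
\]
and $|R_n|\le Ca_n$ by (\ref{comp}). Since $\nu_n\simeq g$,
\[
  m(P_w\Gamma_n)=\frac{m(\nu_n\,S_nP_w)}{a_n}
  =\frac{m(g\,S_nP_w)}{a_n}+\frac{m((\nu_n-g)R_n)}{a_n}.
\]
This is bounded, by (\ref{green}). In particular $U_n(i,-i)\le C$.

Under (A2), the first term on the right tends to $m(g)$, by Lemmas
\ref{lem-orbit} and \ref{lem-sums}. The second tends to zero. Indeed,
$R_n/a_n$ is bounded and converges locally uniformly to a constant, while
$(\nu_n)$ is tight and $m(\nu_n-g)=0$. Hence, under (A2),
$U_n\to m(g)-\bar r$ at every point of $D_-$.

\smallskip
\emph{Step 3: reduction to slices.} Let $\tilde U_n:=U_n\circ T^{-1}$. By
Lemma \ref{lem-hardy} it is a constant plus the real part of some
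$Y\in H^2_-$. We claim that, for $w=(\xi,\eta)$,
\begin{equation}\label{slices}
  P_w\,\tilde U_n\simeq P_w\,\big[\tilde U_n(\xi,p)+\tilde U_n(q,\bar\eta)
  -\tilde U_n(\xi,\bar\eta)\big],
\end{equation}
where one variable of each slice is real and the other is complex. To see
this, let
\[
  \Delta(q,p):=Y(q,p)-Y(\xi,p)-Y(q,\bar\eta)+Y(\xi,\bar\eta),
\]
and take $X\in H^\infty_+$. The product $X\Delta$ is holomorphic in $q\in\HH$
and vanishes at $q=\xi$, so its integral against $P_\xi(q)\,dq$ is zero.
Likewise $X\overline\Delta$ is holomorphic in $p\in\HH$ and vanishes at
$p=\eta$. Thus $m(XP_w\re\Delta)=0$, which is (\ref{slices}).

Summing (\ref{slices}) over the kernels that make up $\chi$, we obtain
$L_n\nu_n\simeq e_n$, where
\begin{align*}
  e_n(q,p):={}&\chi_1(p)\sum_j\omega_jP_{\zeta_j}(q)\,\tilde U_n(\zeta_j,p)
  +\chi_1(q)\sum_l\omega_lP_{\zeta_l}(p)\,\tilde U_n(q,\bar\zeta_l)\\
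  &-\sum_{j,l}\omega_j\omega_lP_{\zeta_j}(q)P_{\zeta_l}(p)\,
  \tilde U_n(\zeta_j,\bar\zeta_l)+\chi(q,p)\,r_n(T^{-1}(q,p)).
\end{align*}
The point is that $T^{-1}$ sends the slices into the interior of $D_-$. For
real $q$ and $p$,
\begin{align*}
  \tilde U_n(\zeta_j,p)&=U_n\big(\zeta_j-p,\ p-h(\zeta_j-p)\big),\\
  \tilde U_n(q,\bar\zeta_l)&=U_n\big(q+\zeta_l,\ \bar\zeta_l-h(q+\zeta_l)\big).
\end{align*}
Under (A2), Steps 1 and 2 therefore give $e_n\to m(g)\chi$ almost
everywhere.

It remains to bound $e_n$. For $\zeta\in\HH$ set
$\kappa(\zeta):=|\zeta+i|^2/\im\zeta$. Then $P_\zeta\le\kappa(\zeta)P_i$,
and since $U_n\ge0$,
\[
  U_n(\xi,\bar\eta)\le\kappa(\xi)\,\kappa(\eta)\,U_n(i,-i).
\]
We have $\kappa(-\bar\zeta)=\kappa(\zeta)$, and
$\kappa(\zeta+\tau)\le(1+|\tau|)^2\kappa(\zeta)$ when $\im\tau\ge0$. The
Schwarz--Pick lemma gives $\kappa(h(\zeta))\le C\kappa(\zeta)$. It follows
that
\[
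  0\le\tilde U_n(\zeta_j,p)\le C(1+p^2)^3,\qquad
  0\le\tilde U_n(q,\bar\zeta_l)\le C(1+q^2)^2 .
\]
As $\chi_1(t)\le C(1+t^2)^{-4}$, we conclude that $|e_n|\le CP$. \qed

\begin{proposition}\label{prop-mom}
Under {\rm (A1)}, for every $k\ge1$ there is a constant $C_k$ such that
$m(P\,(S_n\chi)^k)\le C_ka_n^k$. Under {\rm (A2)}, for every $z\in D_+$,
\[
  \lim_{n\to\infty}a_n^{-k}\,m(P_z\,(S_n\chi)^k)=k!\,.
\]
\end{proposition}

\proof We first show, by induction on $k$, that $m(L_n^k\nu_n)$ is bounded
for every $g$-sequence. For $k=0$ it equals $m(g)$. With $e_n$ and $C$ as in
Lemma \ref{lem-key}, the functions $\nu_n':=L_n\nu_n+CP-e_n$ form a
$CP$-sequence, and $\nu_n'\ge L_n\nu_n$. Hence
$m(L_n^k\nu_n)\le m(L_n^{k-1}\nu_n')$, which completes the induction.

Let $Z_n:=\sum_{j=1}^n\chi\circ T^j$, which differs from $S_n\chi$ by a
bounded function, and let
\[
  O_{n,k}:=\sum_{1\le j_1<\dots<j_k\le n}\ \prod_{l=1}^k\chi\circ T^{j_l}.
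\]
Since $\chi$ is bounded,
\begin{equation}\label{diag}
  0\le Z_n^k-k!\,O_{n,k}\le C_kZ_n^{k-1}.
\end{equation}
By (\ref{iter}), for $\nu\ge0$ and $n':=\lfloor n/k\rfloor\ge1$,
\begin{equation}\label{sandwich}
  a_{n'}^k\,m(L_{n'}^k\nu)\le m(\nu\,O_{n,k})\le a_n^k\,m(L_n^k\nu).
\end{equation}
Taking $\nu=P$ and using induction on $k$ gives the first assertion.

Now assume (A2). We show, again by induction, that
$m(L_n^k\nu_n)\to m(g)$ for every $g$-sequence. Let
$\delta_n:=e_n-m(g)\chi$. Then $|\delta_n|\le C'P$ for some $C'$, and
$\|\delta_n\|_1\to0$ by dominated convergence. The functions
$\nu_n'':=L_n\nu_n-\delta_n+C'P$ form an $(m(g)\chi+C'P)$-sequence, and
\[
  m(L_n^k\nu_n)=m(L_n^{k-1}\nu_n'')-C'\,m(L_n^{k-1}P)+m(L_n^{k-1}\delta_n).
\]
By the inductive hypothesis, the first two terms together tend to $m(g)$. By
(\ref{iter}) and the Cauchy--Schwarz inequality, the modulus of the last one
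is at most
\[
  m\big(|\delta_n|\,(Z_{kn}/a_n)^{k-1}\big)\le
  \|\delta_n\|_1^{1/2}\,\Big(C'\,m\big(P\,(Z_{kn}/a_n)^{2k-2}\big)\Big)^{1/2}.
\]
This tends to zero by the first assertion, and the induction is complete.

Finally take $\nu_n=P_z$. Since $a_{n'}\sim a_n\to\infty$, the second
assertion follows from (\ref{diag}) and (\ref{sandwich}). \qed

\proofof{Theorem \ref{thm-main}} The exponential law is determined by its
moments $k!$. By Proposition \ref{prop-mom}, $S_n\chi/a_n$ converges in law
to $\mathcal E$ under every measure $P_z\,m$. Since $\cP$ is dense in $L^1$,
the convergence holds in the strong distributional sense.

As $a_n\to\infty$ and $S_n\chi$ increases with $n$, we get
$S_n\chi\to\infty$ almost everywhere. So $T$ is conservative, and it is
ergodic by Theorem \ref{thm-dich}. Hopf's ratio ergodic theorem
\cite[\S2.2]{a97} gives $S_nf/S_n\chi\to m(f)$ almost everywhere, for every
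$f\in L^1$. The asymptotics of $a_n$ are in Lemma \ref{lem-orbit}. \qed

\subsection{Case of odd forces}

\proofof{Theorem \ref{thm-odd}} By Lemma \ref{lem-test}, condition
(\ref{test}) means that $a_n\to\infty$. If $a_n$ is bounded, then
(\ref{green}) shows that $S_nP$ is bounded almost everywhere, and $T$ is
totally dissipative.

Suppose that $a_n\to\infty$. We need a lower bound for the first moment. Fix
$n$ and consider
\[
  \Phi(q,p):=-\sum_{j=1}^n\frac1{(q-p+iu_j)(q+iu_j)},\qquad
  \Sigma_n:=\sum_{j,k=1}^n\frac1{(u_j+u_k)^2}.
\]
Computing in the variables $(q-p,q)$ gives $\|\Phi\|_2^2=4\pi^2\Sigma_n$.
The function $\Phi$ belongs to $H^2_-$, whereas
\[
  \Phi\circ T=-\sum_{j=1}^n\frac1{(q_0+iu_j)(q_1+iu_j)}
\]
belongs to $H^2_+$. By Lemma \ref{lem-hardy}, $\Phi\circ T^k$ lies in
$H^2_+$ for $k\ge1$ and in $H^2_-$ for $k\le0$. In view of (\ref{split}),
the functions $\Phi\circ T^k$ are pairwise orthogonal. Hence
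$\|S_{2n}\Phi\|_2^2=8\pi^2n\Sigma_n$.

By (A3), the forward orbit of $(i,i)$ and the backward orbit of $(i,-i)$
have purely imaginary coordinates. So
\[
  m(P\cdot\Phi\circ T^k)=\sum_{j=1}^n\frac1{(u_{k-1}+u_j)(u_k+u_j)}
  \qquad(k\ge1),
\]
and $m(P\cdot\Phi\circ T^k)=\Phi(T^k(i,-i))>0$ for $k\le0$. Therefore
\[
  \langle S_{2n}\Phi,S_{2n}P\rangle
  =\sum_{|k|<2n}(2n-|k|)\,m(P\cdot\Phi\circ T^k)\ge n\Sigma_n .
\]
Since $u_j\le2jv_j$, we have
$\Sigma_n\ge\sum_{j=1}^nj/(4u_j^2)\ge a_n/C$. The Cauchy--Schwarz inequality
now yields
\[
  \|S_{2n}P\|_2^2\ge\frac{n\Sigma_n}{8\pi^2}\ge\frac{na_n}C .
\]

Because $u_k,v_k\to\infty$, Lemma \ref{lem-var}(b) gives
$\|S_{2n}(\chi-P)\|_2^2=o(na_n)$. So, for large $n$,
\[
  m(\chi\,S_{2n}\chi)\ge\frac{\|S_{2n}\chi\|_2^2}{4n}\ge\frac{a_n}C .
\]
On the other hand, $m(\chi\,(S_{2n}\chi)^2)\le Ca_n^2$ by Proposition
\ref{prop-mom}. By the Paley--Zygmund inequality, the event
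$\{S_{2n}\chi\ge a_n/C\}$ has probability bounded below under $\chi m$, for
a suitable $C$. Thus $S_n\chi\to\infty$ on a set of positive measure. By
Theorem \ref{thm-dich}, $T$ is conservative and ergodic. \qed

\section{Proof of global-local mixing}
\label{sec-glm}

\proofof{Theorem \ref{thm-glm}} (a) By density we may assume $g=P_z$. We
regard $P_z\,m$ as a probability measure. From (\ref{map}),
\[
  np_n-q_n=\Theta_n-q_0,\qquad\text{where}\qquad
  \Theta_n:=\sum_{j=1}^{n-1}j\,h(q_j).
\]
For $t\ge0$, the functions $e^{itq_n}$ and $e^{it\Theta_n}$ belong to
$H^\infty_+$, by Lemma \ref{lem-hardy}. Their expectations are their values
at $z$. So $q_n$ and, for $n\ge2$, $\Theta_n$ are Cauchy variables, with
parameters $q_n(z)$ and $\Theta_n(z)$.

By Lemma \ref{lem-orbit}, $j\,h(q_j(z))\to0$, so that $\Theta_n(z)=o(n)$.
Hence $p_n-q_n/n\to0$ in probability. For admissible $F$ it follows that
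\[
  m((F\circ T^n)P_z)=m\big(F(q_n,q_n/n)\,P_z\big)+o(1)
  =\int_\R F(np,p)\,P_{q_n(z)/n}(p)\,dp+o(1).
\]
Since $q_n(z)/n\sim i\ell_n$, we have
$\|P_{q_n(z)/n}-P_{i\ell_n}\|_1\to0$. All the errors depend on $F$ only
through its bound and its modulus of continuity.

(b) Fix $\eps>0$. Choose $A$ and $B_0$ such that the average of $F$ on
$V_{A,B,\theta}$ is within $\eps$ of $\avg(F)$ for all $B\ge B_0$ and all
$\theta$. For $\theta=n$ this average is
\[
  \frac1{2A}\int_{-A}^A\frac1{2B}\int_{-B}^BF(np+t,p)\,dp\,dt .
\]
In the inner integral replace $p$ by $p-t/n$, and use the uniform continuity
of $F$ in $p$. We find that, for all large $n$ and all $B\ge B_0$,
\[
  \Big|\frac1{2B}\int_{-B}^BF(np,p)\,dp-\avg(F)\Big|\le2\eps .
\]

We conclude with the slicing argument of \cite[Sect.~5]{bgl}. The density
$P_{i\ell_n}$ is even and decreasing on $\R^+$, so it is a mixture of the
uniform densities on the intervals $[-B,B]$. The total weight of the
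intervals with $B<B_0$ is at most $2B_0/(\pi\ell_n)$, which tends to zero.
Hence $\int F(np,p)P_{i\ell_n}(p)\,dp\to\avg(F)$, and (a) gives the claim.
\qed

\appendix

\section{Appendix: Proofs of technical results}
\label{sec-tech}

\subsection{Proof of Lemma \ref{lem-orbit}}

By the observation after (\ref{back}), it suffices to treat forward orbits.
We have $\im q_n\ge n\im p_0$ and $|h(q)|\le c/\im q$. Therefore
$p_n=O(\log n)$ and $q_n=O(n\log n)$, whence
$\log q_n=\log n+O(\log\log n)$.

Consider the complex energy $E_n:=\frac12p_n^2+c\log q_n$. Since
$h(q)=-c/q+O(|q|^{-2})$,
\[
  E_{n+1}-E_n=p_{n+1}h(q_n)-\tfrac12h(q_n)^2
  +c\log\Big(1+\frac{p_{n+1}}{q_n}\Big)=O\Big(\frac{\log^2n}{n^2}\Big).
\]
So $E_n$ is bounded and $p_n^2\sim-2c\log n$. As $\im p_n>0$, this gives
$p_n\sim i\ell_n$. Summation gives $q_n\sim in\ell_n$. Finally,
$u_kv_k\sim2c\,k\log k$. \qed

\subsection{Proof of Lemma \ref{lem-test}}

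Let $\phi(u):=\im h(iu)$, so that $v_{k+1}=v_k+\phi(u_k)$ and
$u_{k+1}=u_k+v_{k+1}$. Harnack's inequality gives $\phi(u)\ge\phi(1)/u$ for
$u\ge1$. If $v_k$ were bounded, we would have $u_k\le C(k+1)$ and thus
$\sum_k\phi(u_k)=\infty$, a contradiction. So $v_k\to\infty$.

By (\ref{comp}) and Harnack's inequality again, $\phi(u)\asymp\phi(u_k)$ for
$u\in[u_k,u_{k+1}]$. Hence
\[
  v_{k+1}^2-v_k^2\asymp v_{k+1}\phi(u_k)\asymp W(u_{k+1})-W(u_k).
\]
Since $v_0^2=1=W(u_0)$, it follows that $W(u)\asymp v_{k+1}^2$ on
$[u_k,u_{k+1}]$. Therefore
\[
  \int_{u_k}^{u_{k+1}}\frac{du}{uW(u)}\asymp\frac1{u_{k+1}v_{k+1}},
\]
and the lemma follows by summing over $k$. \qed

\subsection{Proof of Lemma \ref{lem-sums}}

The bracket in (\ref{exact}) consists of two single terms and two sums. By
Lemma \ref{lem-orbit}, each single term is asymptotic to $1/(n\ell_n^2)$.

In the first sum, $q_k-\bar s_{n-k}$ and $q_{k+1}-\bar s_{n-k-1}$ are both
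asymptotic to $in\ell_n$, uniformly in $k$, because $\ell_n$ is slowly
varying. With its minus sign, this sum also contributes
$(1+o(1))/(n\ell_n^2)$.

For the second sum we use
\[
  h[q,s]=\int\frac{d\sigma(t)}{(q-t)(s-t)}.
\]
For fixed $N$, the terms with $k<N$ or $n-k<N$ are $O(n^{-1}\ell_n^{-3})$.
Each of the other terms equals
\[
  \frac c{k\ell_k\,(n-k)\ell_{n-k}\,(\ell_k+\ell_{n-k})^2}
\]
times a factor that tends to 1, uniformly, as $N\to\infty$. This expression
is symmetric in $k$ and $n-k$. For $k\le n/2$ we have
$\ell_{n-k}\sim\ell_n$ and $1/(n-k)=1/n+O(k/n^2)$, and the error term
contributes $O(n^{-1}\ell_n^{-3})$ in total. Since
$\ell_{k+1}-\ell_k\sim c/(k\ell_k)$, the sum is asymptotic to
\[
  \frac2{n\ell_n}\int_0^{\ell_n}\frac{dt}{(t+\ell_n)^2}=\frac1{n\ell_n^2}.
\]
It enters (\ref{exact}) with a minus sign.

Altogether, the right-hand side of (\ref{exact}) is asymptotic to
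\[
  \frac{1+1+1-1}{n\ell_n^2}=\frac1{c\,n\log n},
\]
as claimed. \qed

\end{document}
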